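\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title[The Benjamin--Ono equation at the critical regularity]
{Global well-posedness of the Benjamin--Ono equation on the line at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Benjamin--Ono equation is globally well-posed in $H^{-1/2,\sqrt{\log}}(\R)$, and that no smaller power of the logarithm suffices. For data obeying a one-sided bound, with a sharp constant, we remove the logarithm: the solution map is then continuous in the critical norm of $H^{-1/2}(\R)+L^1(\R)$.
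\end{abstract}
\maketitle

\section{Introduction}\label{intro}

This paper concerns real-valued solutions of the Benjamin--Ono equation on the line,
\begin{equation}\label{BO}
\begin{cases}
\partial_tu-\mathcal{H}\partial_x^2u+\partial_x(u^2)=0;\\
u(0)=\phi.
\end{cases}
\end{equation}
Here $\mathcal H$ is the Hilbert transform, so that $\mathcal H\partial_x=|D|$ with $D=-i\partial_x$.\footnote{The function $-2u(-x,t)$ solves the equation as normalized in \cite{IK}. We use the norms $\|f\|_{H^\sigma}=\|(1+|\xi|)^\sigma\widehat f\|_{L^2}$, with the unitary Fourier transform. A subscript $r$ indicates a space of real-valued distributions.} The equation is invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$, which preserves both the $\dot H^{-1/2}$ norm and the $L^1$ norm of the data.

Tao \cite{Tao} proved global well-posedness in $H^\sigma_r(\R)$ for $\sigma\geq1$, and Ionescu and Kenig \cite{IK} for $\sigma\geq0$ (see also \cite{MP}). The best previous result on the line is that of Killip, Laurens, and Vi\c san \cite{KLV}, which covers $\sigma>-1/2$; see the recent survey \cite{GGM}. On the torus, G\'erard, Kappeler, and Topalov \cite{GKT} proved well-posedness for $\sigma>-1/2$ and ill-posedness for $\sigma=-1/2$. G\'erard and Topalov \cite{GT} then used Birkhoff coordinates to reach the space $H^{-1/2,\sqrt{\log}}(\mathbb T)$, and raised the corresponding question on the line. We answer this question, and then treat a larger class of data in a critical topology.

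For $\alpha\in\R$ let $X^\alpha$ be the Hilbert space with norm
\[
\|\phi\|_{X^\alpha}^2=\int_\R\frac{\log^\alpha(2+|\xi|)}{1+|\xi|}\,|\widehat\phi(\xi)|^2\,d\xi .
\]
Thus $X^0=H^{-1/2}$, $X^1=H^{-1/2,\sqrt{\log}}$, and each $X^\alpha$ contains $H^\sigma$ for all $\sigma>-1/2$. Let $Y=H^{-1/2}_r+L^1_r$. Every $\phi\in H^\infty_r=\bigcap_\sigma H^\sigma_r$ generates a unique solution $S^\infty(\phi)\in C(\R:H^\infty_r)$ of \eqref{BO}, see \cite{ABFS}. We write $S^\infty_T(\phi)$ for this solution on $[-T,T]$. As in \cite{IK,KLV,GT}, rough solutions are defined by continuous extension of $S_T^\infty$.

\begin{theorem}\label{Main1}
(a) Let $\alpha\geq1$. For every $T>0$ the mapping $S^\infty_T$ has a unique continuous extension
\[
S_T:X^\alpha_r\to C([-T,T]:X^\alpha_r).
\]
Each point of $X^\alpha_r$ has a neighborhood on which $\|S_T(\phi)(t)\|_{X^\alpha}\leq C\|\phi\|_{X^\alpha}$ for all $T$ and all $|t|\le T$, with a single constant $C$.

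(b) There is a sequence $\phi_n\in H^\infty_r$, bounded in $X^1$ and tending to $0$ in $L^1$ and in $X^\alpha$ for all $\alpha<1$, such that, for every $T>0$, $S^\infty_T(\phi_n)$ converges in $C([-T,T]:Y)$ to a nonzero limit. Hence, if $\alpha<1$, $S^\infty_T$ is not continuous from the $X^\alpha$ topology even into $\mathcal D'(\R\times(-T,T))$.
\end{theorem}

In particular \eqref{BO} is ill-posed in $H^{-1/2}_r(\R)$. However, the obstruction has a sign. Let $H^\sigma_+$ be the subspace of $H^\sigma$ with Fourier support in $[0,\infty)$. For $a,\kappa,A>0$ let $K(a,\kappa,A)$ be the set of $\phi\in Y$ such that
\begin{equation}\label{K}
\int_\R\phi\,(|1+f|^2-1)\,dx\leq a\int_\R \overline f\,(D+\kappa)f\,dx+A\quad\text{ for all }f\in H^1_+.
\end{equation}
This is a closed, convex, translation-invariant subset of $Y$, and we give it the metric of $Y$.

\begin{theorem}\label{Main2}
Let $a\in(0,1)$ and $\kappa,A,T>0$. Then $H^\infty_r\cap K(a,\kappa,A)$ is dense in $K(a,\kappa,A)$, and the restriction of $S^\infty_T$ to this set extends to a continuous mapping
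\[
K(a,\kappa,A)\to C([-T,T]:Y).
\]
No such extension exists if $a=1$ and $A$ is large.
\end{theorem}

Theorem \ref{Main2} applies to every $\phi_1-\phi_2$ with $\phi_1\in X^1_r$ and $0\leq\phi_2\in L^1$ (see the remark in section \ref{proof1}). In particular it applies to every integrable function that is bounded from above. Such a function need not belong to $H^{-1/2}$.

We do not claim that the sets in Theorem \ref{Main2} are invariant. To obtain an invariant critical phase space we change the unknown. For $\psi\in H^\infty_r$ let
\begin{equation}\label{M}
M(\psi)=\tfrac12|D|\psi+\tfrac12e^{-\psi}|D|(e^\psi-1)+1-e^{-\psi}.
\end{equation}
This is the transformation of Bock and Kruskal \cite{BK}, written in a logarithmic variable. We will see that $M$ is injective on $H^\infty_r$, that its range contains a rescaling of every $\phi\in H^\infty_r$, and that it extends to a continuous mapping $H^{1/2}_r\to Y$.

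\begin{theorem}\label{Main3}
There is a unique jointly continuous flow $\Phi:\R\times H^{1/2}_r\to H^{1/2}_r$ that preserves $H^\infty_r$ and satisfies
\[
M(\Phi_t\psi)=S^\infty(M(\psi))(t)\quad\text{ for all }\psi\in H^\infty_r,\ t\in\R.
\]
It conserves the functional $E$ defined in \eqref{E}. Moreover, if $\|\psi_j\|_{H^{1/2}}\leq A$ and $|t_j|\leq T$, $j=1,2$, then
\begin{equation}\label{holder}
\|\Phi_{t_1}\psi_1-\Phi_{t_2}\psi_2\|_{L^2}\leq C_{A,T}\big(\|\psi_1-\psi_2\|_{L^2}+|t_1-t_2|\big)^{1/200}.
\end{equation}
\end{theorem}

We turn to the ideas in the proofs and their sources. Let $L_u$ be the Lax operator and $\Pi$ the projection to positive frequencies. The use of $m=(L_u+1)^{-1}\Pi u$ as a gauge, and its relation to the Bock--Kruskal transformation, come from \cite{KLV}. Our first observation is that the known conserved quantity $\ip{m}{\Pi u}$ becomes, in the variable $\psi$, an explicit functional that controls the $H^{1/2}$ norm with no logarithmic loss. The role of $M$ is like that of the Miura map for the KdV equation, cf.\ \cite{KPST}. The second observation is that the $L^2$ distance between two gauges controls the distance between the resolvents in operator norm. The third is a quantitative estimate showing that the resolvent at time $0$ controls the evolution.

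This last estimate rests on the commutator identities behind G\'erard's explicit formula \cite{G}, in the form used in \cite{KLV,BKV}; we include their proofs. Explicit formulas were used to extend the flows of other equations in \cite{GP,Ba,KLV2}. The a priori bound in Theorem \ref{Main1} (a) follows the method of \cite{Tal,KLV}. The example in Theorem \ref{Main1} (b) is modeled on the approximation of point interactions in the plane \cite{AGHH}; for periodic examples see \cite{GKT,GT}. The only facts about \eqref{BO} that we use without proof are the existence and uniqueness of smooth solutions and the Lax equation \eqref{lax}.

The plan of the paper is as follows. In sections \ref{gauge} and \ref{prop} we study the mapping $M$ and its inverse. In section \ref{resolvent} we compare the resolvents of two Lax operators, and in section \ref{linear} we compare the associated unitary evolutions. We prove the theorems in sections \ref{proof2} and \ref{proof1}.

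\section{The gauge transformation}\label{gauge}

We write $\ip fg=\int f\overline g\,dx$, and $\|\cdot\|$ for the $L^2$ norm or the corresponding operator norm. Let $\Pi$ and $\Pi_-=1-\Pi$ be the projections onto $L^2_+=H^0_+$ and onto its complex conjugate $L^2_-$. We identify $L^2_+$ with the Hardy space of the upper half-plane $\C_+$. Let $P_{\leq N}$ be the Fourier multiplier $\mathbf 1_{[-N,N]}$, and $P_{>N}=1-P_{\leq N}$. We set
\[
\delta f(x,y)=f(y)-f(x),\qquad d\nu=\frac{dx\,dy}{2\pi(x-y)^2},\qquad F(s)=e^s-1-s\geq0,
\]
and recall that
\begin{equation}\label{half}
|D|f(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(x)-f(y)}{(x-y)^2}\,dy,\qquad \int_\R g\,|D|f\,dx=\int_{\R^2}\delta f\,\delta g\,d\nu .
\end{equation}
The operator $|D|$ is understood to annihilate constants. By the first formula,
\begin{equation}\label{rho}
M(\psi)=(|D|+1)\psi-\rho_\psi,\qquad \rho_\psi(x)=\frac1{2\pi}\int_\R\frac{F(\psi(y)-\psi(x))}{(x-y)^2}\,dy+F(-\psi(x)).
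\end{equation}
We define
\begin{equation}\label{E}
E(\psi)=\int\rho_\psi\,dx=\int(\cosh\delta\psi-1)\,d\nu+\int F(-\psi)\,dx,
\end{equation}
where the second expression comes from symmetrizing in $x$ and $y$. If $\psi\in H^\infty_r$, $w=e^\psi$, and $\chi\in H^1_r$, the second formula in \eqref{half} gives
\begin{equation}\label{weak}
\int M(\psi)\chi\,dx=\frac12\int\big[\delta\psi\,\delta\chi+\delta w\,\delta(\chi/w)\big]\,d\nu+\int(1-1/w)\chi\,dx .
\end{equation}

We also need a form of Carleson's formula \cite{Ca}: for $\psi\in H^1_r$,
\begin{equation}\label{I}
I(\psi):=\|e^{\Pi\psi}-1\|_{H^{1/2}}^2=\frac12\int\delta\psi\,\delta(e^\psi)\,d\nu+\int F(\psi)\,dx .
\end{equation}
To see this let $h=\Pi\psi$, $m=e^h-1\in H^1_+$, and $w=|1+m|^2=e^\psi$. A product of two functions in $L^2_+$ has integral zero. Hence $\ip{Dm}m=\int(w-1-m)Dh=\int(w-1)Dh$. Taking real parts, this equals $\frac12\int(w-1)|D|\psi$. Likewise $F(\psi)=|m|^2+2\re(m-h)$ and $\int(m-h)=0$, which proves \eqref{I}.

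For $q\in H^\infty_r$ let $T_qf=\Pi(qf)$ and $L_q=D-T_q$. The operator $L_q$ is self-adjoint on $L^2_+$ with domain $H^1_+$. Let
\[
\cO=\{q\in H^\infty_r:\ \inf\operatorname{spec}L_q>-1\}.
\]
This set contains all $q\in H^\infty_r$ with $\|q\|_{L^\infty}<1$, hence a rescaling of any element of $H^\infty_r$. For $q\in\cO$ and $\lambda\geq1$ we define
\[
R(\lambda,q)=(L_q+\lambda)^{-1},\qquad m(\lambda,q)=R(\lambda,q)\Pi q\in H^\infty_+,\qquad\beta(q)=\ip{m(1,q)}{\Pi q}.
\]
Completing the square, with $m=m(1,q)$ and $f\in H^1_+$, we have
\begin{equation}\label{Q}
Q_q(f):=\int q\,(|1+f|^2-1)\,dx-\|f\|_{H^{1/2}}^2=\beta(q)-\ip{(L_q+1)(f-m)}{f-m}.
\end{equation}

\begin{lemma}\label{Lgauge}
The mapping $M$ is a bijection from $H^\infty_r$ onto $\cO$. If $q=M(\psi)$ then
\begin{equation}\label{dict}
m(1,q)=e^{\Pi\psi}-1,\qquad\beta(q)=E(\psi),\qquad L_q+1\geq\tfrac14\big(1+\|m(1,q)\|^2\big)^{-1}.
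\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lgauge}]
Let $q\in H^\infty_r$, $m\in H^\infty_+$, $W=1+m$, and $w=|W|^2$. The equation $(L_q+1)m=\Pi q$ says that $DW-qW+W\in1+H^\infty_-$. Consider the identity
\begin{equation}\label{star}
\overline W\,(DW-qW+W)=1+\Pi_-Dw .
\end{equation}
Both sides always have imaginary part $-\frac12\partial_xw$. So \eqref{star} is equivalent to its real part,
\begin{equation}\label{star2}
qw=\re(\overline WDW)+\tfrac12|D|w+w-1 .
\end{equation}
If $(L_q+1)m=\Pi q$ then \eqref{star} holds, because the difference of the two sides is real-valued and lies in $L^2_-$. If $W=e^{\Pi\psi}$ with $\psi\in H^\infty_r$, the converse is true as well, since $1/\overline W\in1+H^\infty_-$. In that case \eqref{star2} is exactly the relation $q=M(\psi)$.

Assume first that $q=M(\psi)$, and let $W=e^{\Pi\psi}$. Then \eqref{star} holds and $(L_q+1)m=\Pi q$. Any $f\in H^\infty_+$ has the form $f=Wg$ with $g\in H^\infty_+$, and \eqref{star} gives
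\[
\ip{(L_q+1)f}f=\int w\,\re(\overline g\,|D|g)\,dx+\int\big(1-\tfrac12|D|w\big)|g|^2\,dx .
\]
We write $w=1+(w-1)$ and use \eqref{half}, together with its consequence
\[
\re(\overline g\,|D|g)(x)-\tfrac12|D|(|g|^2)(x)=\frac1{2\pi}\int\frac{|g(x)-g(y)|^2}{(x-y)^2}\,dy .
\]
The result is a ground state representation, in terms of the local Dirichlet integral of \cite{RS}:
\[
\ip{(L_q+1)f}f=\|g\|^2+\int w(x)|\delta g|^2\,d\nu .
\]
The integral of $w$ over any unit interval is at most $2+2\|m\|^2$. Therefore
\[
\|f\|^2\leq2\iint_{|x-y|\leq1/2}w(x)\big(|\delta g|^2+|g(y)|^2\big)\,dxdy\leq\pi\int w(x)|\delta g|^2\,d\nu+4(1+\|m\|^2)\|g\|^2 .
\]
This proves that $q\in\cO$, as well as the first and third claims in \eqref{dict}. Since $\psi=\log|1+m(1,q)|^2$, the mapping $M$ is injective. Formula \eqref{weak} with $\chi=w-1$ reads $\int q(w-1)=I(\psi)+E(\psi)$. Hence $\beta(q)=Q_q(m)=E(\psi)$.

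Assume now that $q\in\cO$, and let $m=m(1,q)$. If $W(x_0)=0$ for some $x_0\in\R$, then \eqref{star2} gives $|D|w(x_0)=2$, while \eqref{half} gives $|D|w(x_0)\leq0$. So $W$ has no real zeros. The same applies to $\theta q\in\cO$, $\theta\in[0,1]$, and $\theta\mapsto m(1,\theta q)$ is continuous in $H^1$. Thus $W$ has winding number zero on $\R\cup\{\infty\}$. As $\widehat m\in L^1$, the function $W$ is continuous on $\overline{\C_+}$ and tends to $1$ at infinity. By the argument principle it has no zeros in $\overline{\C_+}$.

Let $h$ be the branch of $\log W$ that vanishes at infinity. It is bounded, $|h|\leq2|m|$ outside a compact subset of $\overline{\C_+}$, and $\partial_xh=\partial_xm/W$. Hence $h\in H^\infty_+$. With $\psi=2\re h$ we get $W=e^{\Pi\psi}$, and so $q=M(\psi)$.
\end{proof}

\section{Properties of the mapping $M$}\label{prop}

We begin with an inequality of Trudinger type.

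\begin{lemma}\label{Ltrud}
If $2\leq p<\infty$ then $\|f\|_{L^p}+\|\delta f\|_{L^p(\nu)}\leq C\sqrt p\,\|f\|_{H^{1/2}}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Ltrud}]
We may assume that $p>2$ and $\|f\|_{H^{1/2}}=1$. Let $1/r=1/2-1/p$. The Hausdorff--Young and H\"older inequalities give $\|f\|_{L^p}\leq\|(1+|\xi|)^{-1/2}\|_{L^r}\leq\sqrt p$. Next let
\[
k(s)=\min(|s|^{1/4},|s|^{-1/(2p)}),\qquad b(y)=\|k(y\xi)|\xi|^{1/2}\widehat f(\xi)\|_{L^2_\xi}.
\]
Then $b\leq1$ and $\int b(y)^2\,dy/|y|\leq4+2p$. The same two inequalities give
\[
\|f(\cdot+y)-f\|_{L^p}\leq2|y|^{1/p}b(y)\big\|\min(1,|s|^{-1/2+1/(2p)})\big\|_{L^r_s}\leq C\sqrt p\,|y|^{1/p}b(y).
\]
We raise this to the power $p$ and integrate against $dy/y^2$.
\end{proof}

\begin{lemma}\label{LE}
(a) Formulas \eqref{rho} and \eqref{E} define mappings $M:H^{1/2}_r\to Y$ and $E:H^{1/2}_r\to[0,\infty)$ that are Lipschitz on bounded sets. Moreover $\|\psi\|_{H^{1/2}}\leq C(1+E(\psi))$.

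(b) If $\psi_n$ is bounded in $H^{1/2}_r$ and $\psi_n\to\psi$ in $L^2$, then $E(\psi)\leq\liminf E(\psi_n)$. If in addition $E(\psi_n)\to E(\psi)$, then $\psi_n\to\psi$ in $H^{1/2}$.

(c) If $\psi_j\in H^{1/2}_r$, $\|\psi_j\|_{H^{1/2}}\leq A$, $m_j=e^{\Pi\psi_j}-1$, $j=1,2$, and $N\geq1$, then
\[
\|m_1-m_2\|^2\leq C_A\|\psi_1-\psi_2\|,\quad\|\psi_1-\psi_2\|^2\leq C_A\|m_1-m_2\|,\quad\|P_{>N}m_j\|\leq C_AN^{-1/4}.
\]
In particular $\|m_j\|\le C_A$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LE}]
For part (a) we expand $F(s)=\sum_{k\geq2}s^k/k!$ and use
\[
\|f^k-g^k\|_{L^1}\leq k\|f-g\|_{L^k}(\|f\|_{L^k}+\|g\|_{L^k})^{k-1}
\]
for the measures $dx$ and $\nu$. The series $\sum B^kk^{k/2}/k!$ converges for every $B$. So Lemma \ref{Ltrud} shows that $\psi\mapsto\rho_\psi\in L^1$ is Lipschitz on bounded sets. Next, $\||D|^{1/2}\psi\|^2=\int(\delta\psi)^2d\nu\leq2E(\psi)$. Also $F(-s)\geq C^{-1}\min(s^2,|s|)$, so $\psi$ has norm at most $C(1+E(\psi))$ in $L^1+L^2$. This bounds $\|P_{\leq1}\psi\|$.

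For part (b), note that $\psi_n\to\psi$ weakly in $H^{1/2}$. By Fatou's lemma, both $\frac12\int(\delta\psi)^2d\nu$ and $E(\psi)-\frac12\int(\delta\psi)^2d\nu$ are lower semicontinuous along the sequence. If their sum converges to its value at $\psi$, then so does each of them. In that case $\|\psi_n\|_{H^{1/2}}\to\|\psi\|_{H^{1/2}}$.

For part (c) let $g=|\Pi\psi_1|+|\Pi\psi_2|$. Expanding the exponential as in part (a), we get $\|ge^{2g}\|\leq C_A$. Since $\psi_j=2\log|1+m_j|$ and $|1+m_j|\geq e^{-g}$,
\[
|m_1-m_2|^2\leq ge^{2g}|\Pi(\psi_1-\psi_2)|,\qquad|\psi_1-\psi_2|^2\leq4ge^g|m_1-m_2| .
\]
The first two bounds follow. The first one, applied to $\psi_j$ and a translate, gives $\|m_j(\cdot+y)-m_j\|^2\leq C_A|y|^{1/2}$. Averaging over $|y|\leq2/N$ gives the third.
\end{proof}

We will see in section \ref{proof1} that $M$ is not injective on $H^{1/2}_r$. Condition \eqref{K} with $a<1$ selects a continuous branch of the inverse. The proof tests the equation against powers and truncations of the solution, a standard device for elliptic equations (cf.\ \cite{BrK}).

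\begin{proposition}\label{Pinv}
Let $a\in(0,1)$. Then $H^\infty_r\cap K(a,1,A)\subseteq\cO$. If a sequence $q_n$ in this set converges in $Y$, then $M^{-1}(q_n)$ converges in $H^{1/2}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pinv}]
Constants may depend on $a$ and $A$. Let $q\in H^\infty_r\cap K(a,1,A)$. Replacing $f$ by $sf$ in \eqref{K} and letting $s\to\infty$, we get
\begin{equation}\label{sub}
L_q+1\geq(1-a)(D+1).
\end{equation}
Thus $q\in\cO$. Let $\psi=M^{-1}(q)$, $w=e^\psi$, and $m=m(1,q)$. By \eqref{K}, $E(\psi)=Q_q(m)\leq A$. So $\|\psi\|_{H^{1/2}}\leq C$.

\textbf{Step 1: higher integrability.} Fix $p\in(1,1/a)$. The function $\theta(s)=e^{(p-1)s}-e^{-s}$ is increasing, and $(w^p-1)/w=\theta(\psi)$. Hence $\delta w\,\delta((w^p-1)/w)\geq0$, and
\[
(1-1/w)(w^p-1)-F(p\psi)/p=\int_0^\psi e^s(\theta(\psi)-\theta(s))\,ds\geq0 .
\]
We use \eqref{weak} with $\chi=w^p-1$, then \eqref{I}, and then \eqref{K} with $f=e^{p\Pi\psi}-1$. This gives
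\[
p^{-1}I(p\psi)\leq\int q(w^p-1)\,dx\leq aI(p\psi)+A .
\]
Therefore $I(p\psi)\leq C$.

\textbf{Step 2: convergence of $m$.} For $k\geq2$ let $v=\min(w,k)$ and $f=e^{\Pi\log v}-1\in H^1_+$. We apply \eqref{weak} with $\chi=w-v$. Both $\delta\chi$ and $\delta(\chi/w)$ vanish unless $\max(w(x),w(y))>k$. In that case
\[
|\delta\chi|\leq|\delta w|\leq k^{1-p}|\delta(w^p)|,\qquad|\delta(\chi/w)|\leq|\delta\psi| .
\]
Also $0\leq(1-1/w)\chi\leq Ck^{1-p}F(p\psi)$. By Step 1, $\int q(w-v)\leq Ck^{1-p}$. Formula \eqref{I} shows that $I(\log v)\leq I(\psi)$. Consequently
\[
Q_q(f)\geq Q_q(m)-Ck^{1-p}=\beta(q)-Ck^{1-p}.
\]

Let $\widetilde q$ be another element of $H^\infty_r\cap K(a,1,A)$, and $\widetilde m=m(1,\widetilde q)$. By symmetry we may assume that $\beta(\widetilde q)\leq\beta(q)$. Since $v-1$ is a $k$-Lipschitz function of $\psi$ vanishing at $0$, we have $\|v-1\|_{H^{1/2}}+\|v-1\|_{L^\infty}\leq Ck$. So $|Q_q(f)-Q_{\widetilde q}(f)|\leq Ck\|q-\widetilde q\|_Y$. By \eqref{Q} and \eqref{sub},
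\[
\begin{split}
(1-a)\big(\|f-m\|_{H^{1/2}}^2+\|f-\widetilde m\|_{H^{1/2}}^2\big)&\leq\beta(q)-Q_q(f)+\beta(\widetilde q)-Q_{\widetilde q}(f)\\
&\leq Ck^{1-p}+Ck\|q-\widetilde q\|_Y .
\end{split}
\]
As $k$ is arbitrary, $m_n=m(1,q_n)$ converges in $H^{1/2}$. By Lemma \ref{LE} (c), $\psi_n=M^{-1}(q_n)$ converges in $L^2$.

\textbf{Step 3: convergence of $\psi$.} For $k\geq1$ we write
\[
\psi_n=\max(\psi_n,-k)+\zeta_{n,k},\qquad\zeta_{n,k}=\min(\psi_n+k,0).
\]
The first term converges in $L^2$, and $|\delta\max(\psi_n,-k)|\leq2e^{k/2}|\delta m_n|$. The sequence $\delta m_n$ converges in $L^2(\nu)$. By dominated convergence along subsequences, the first term converges in $H^{1/2}$ for each $k$. It remains to prove that $\sup_n\|\delta\zeta_{n,k}\|_{L^2(\nu)}\to0$ as $k\to\infty$.

We use \eqref{weak} with $w=e^{\psi_n}$ and $\chi=e^{\zeta}-1$, where $\zeta=\zeta_{n,k}$. Both $\chi$ and $\chi/w=e^k(1-e^{-\zeta})$ are nondecreasing functions of $\psi_n$, and $(1-1/w)\chi\geq0$. So all the terms in \eqref{weak} are nonnegative. Moreover $|\delta w|\geq e^{-k}|\delta(e^\zeta)|$, whence
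\[
\delta w\,\delta(\chi/w)\geq-\delta(e^\zeta)\,\delta(e^{-\zeta})=2(\cosh\delta\zeta-1)\geq(\delta\zeta)^2 .
\]
Thus $\|\delta\zeta_{n,k}\|^2_{L^2(\nu)}\leq2\int q_n\chi$. Now $|\chi|\leq\min(1,|\psi_n|/k)$ and $|\delta\chi|\leq|\delta\psi_n|$. So $\chi$ is bounded in $H^{1/2}\cap L^\infty$ and $\|\chi\|\leq C/k$, uniformly in $n$. Since $\{q_n\}$ is precompact in $Y$ and $L^2_r$ is dense in $Y$, it follows that $\int q_n\chi\to0$ as $k\to\infty$, uniformly in $n$.
\end{proof}

\section{Resolvent estimates}\label{resolvent}

For $s\geq0$ let $\tau_s$ be the contraction on $L^2_+$ given by $\widehat{\tau_sf}(\xi)=\widehat f(\xi+s)$, $\xi\geq0$. The generator $G$ of this semigroup is
\[
\widehat{Gf}=\partial_\xi\widehat f,\qquad\Dom G=\{f\in L^2_+:\widehat f\in H^1(0,\infty)\}.
\]
For $f\in\Dom G$ let $\ell(f)=\widehat f(0+)$. Integration by parts gives
\begin{equation}\label{green}
\ip{Gf}g+\ip f{Gg}=-\ell(f)\overline{\ell(g)},\qquad f,g\in\Dom G .
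\end{equation}
Throughout, $c=(2\pi)^{-1/2}$. The next lemma is known; compare \cite[Section 3]{BKV}.

\begin{lemma}\label{Lcomm}
Let $q\in\cO$, $\lambda\geq1$, $R=R(\lambda,q)$, and $m=m(\lambda,q)$. If $f\in\Dom G$ then $Rf\in\Dom G$ and
\[
\lambda\,\ell(Rf)=\ell(f)+c\ip fm,\qquad GRf-RGf=-R^2f+c\,\ell(Rf)\,m .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lcomm}]
Let $g=Rf$. For $\xi\geq0$ we have $(\xi+\lambda)\widehat g=\widehat f+\widehat{qg}$, and $qg\in L^1$. So $\widehat g$ is continuous on $[0,\infty)$, and $\lambda\widehat g(0)=\ell(f)+c\ip g{\Pi q}=\ell(f)+c\ip fm$. Next,
\[
\tau_sf=(L_q+\lambda+s)\tau_sg-r_s,\qquad\widehat{r_s}(\xi)=c\int_0^s\widehat q(\xi+s-\eta)\widehat g(\eta)\,d\eta\quad(\xi\geq0),
\]
and $r_s/s\to c\,\widehat g(0)\Pi q$ in $L^2$ as $s\to0$. Hence
\[
s^{-1}(\tau_sg-g)=R\big[s^{-1}(\tau_sf-f)-\tau_sg+s^{-1}r_s\big]\to RGf-Rg+c\,\widehat g(0)m .\qedhere
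\]
\end{proof}

\begin{proposition}\label{Pres}
Let $q_1,q_2\in\cO$, $R_j=R(1,q_j)$, and $m_j=m(1,q_j)$. If $\|m_j\|\leq A$, $j=1,2$, then
\[
\|R_1-R_2\|\leq C_A\|m_1-m_2\|^{1/2}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pres}]
Let $n=m_1-m_2$ and $\Delta=R_1-R_2=R_1T_{q_1-q_2}R_2$. The operator $\Delta$ is self-adjoint. It is compact, because $T_{q_1-q_2}(D+1)^{-1}$ is Hilbert--Schmidt. We may assume that $\mu=\|\Delta\|>0$. After exchanging $q_1$ and $q_2$ if necessary, there is a unit vector $f$ with $\Delta f=\mu f$.

For $g\in\Dom G$, Lemma \ref{Lcomm} gives $\ell(\Delta g)=c\ip gn$ and
\[
(\Delta G-G\Delta)g=(R_1^2-R_2^2)g-c\,\ell(g)n-c^2\big(\ip g{m_1}m_1-\ip g{m_2}m_2\big).
\]
We apply this to $g_s=\tau_sg$ and use \eqref{green}:
\[
\begin{split}
\frac d{ds}\ip{(\mu-\Delta)g_s}{g_s}={}&-\mu|\ell(g_s)|^2+2c\re\big(\ell(g_s)\ip n{g_s}\big)\\
&+c^2\big(|\ip{g_s}{m_1}|^2-|\ip{g_s}{m_2}|^2\big)-\ip{(R_1^2-R_2^2)g_s}{g_s}.
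\end{split}
\]
The first two terms on the right add up to at most $\mu^{-1}\|n\|^2\|g_s\|^2$. With $\gamma=\mu^{-1}\|n\|^2+2A\|n\|$ we obtain
\[
\ip{(\mu-\Delta)g_s}{g_s}-\ip{(\mu-\Delta)g}{g}\leq\int_0^s\ip{(\gamma-R_1^2+R_2^2)g_r}{g_r}\,dr .
\]
By density this holds for all $g\in L^2_+$. For $g=f$ the left-hand side is nonnegative. Dividing by $s$ and letting $s\to0$, we get $\ip{(R_1^2-R_2^2)f}f\leq\gamma$. On the other hand $R_1^2-R_2^2=R_1\Delta+\Delta R_2$ and $R_2\geq0$, so
\[
\ip{(R_1^2-R_2^2)f}f=\mu\ip{(R_1+R_2)f}f\geq\mu\ip{\Delta f}f=\mu^2 .
\]
Thus $\mu^2\leq\mu^{-1}\|n\|^2+2A\|n\|$. This suffices, since $\|n\|\leq2A$.
\end{proof}

\section{Linear estimates}\label{linear}

Let $u=S^\infty(q)$, $q\in H^\infty_r$. The Lax equation, in the form given in \cite{G}, states that
\begin{equation}\label{lax}
\partial_tL_{u}=[B_u,L_u],\qquad B_u=i(T_{|D|u}-T_u^2).
\end{equation}
The operator $B_{u(t)}$ is skew-adjoint on $L^2_+$. It is bounded on each $H^k_+$, $k=0,1,\dots$, and continuous in $t$. So the solution of $\partial_tV=B_uV$, $V(0)=1$, is unitary on $L^2_+$ and invertible on each $H^k_+$. By \eqref{lax}, $L_{u(t)}V(t)=V(t)L_q$. We define
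\[
U_q(t)=V(t)e^{itL_q^2}.
\]
Since $H^k_+=\Dom L_q^k$, the operator $U_q(t)$ has the same three properties. For $f\in H^2_+$ we have $\partial_tU_qf=\cP U_qf$, where $\cP=B_u+iL_u^2$ is the skew-symmetric operator used in \cite{Wu,KLV,BKV}. Since $\cP=iD^2-i(DT_u+T_uD-T_{|D|u})$,
\begin{equation}\label{P}
\widehat{\cP f}(\xi)=i\xi^2\widehat f(\xi)-2ic\int_0^\infty\min(\xi,\eta)\,\widehat u(\xi-\eta)\widehat f(\eta)\,d\eta,\qquad\xi\geq0 .
\end{equation}
Equivalently,
\begin{equation}\label{P2}
\cP f=iD^2f-2\partial_x\Pi(uf)+2f\,\partial_x\Pi u .
\end{equation}
Let $\cD=H^1_+\cap\Dom G$. This space is dense in $L^2_+$ and invariant under $\tau_s$. Part (b) of the next lemma is the mechanism behind the explicit formula of \cite{G}.

\begin{lemma}\label{LU}
Let $q\in\cO$, $u=S^\infty(q)$, and $U=U_q(t)$.

(a) We have $u(t)\in\cO$, $\Pi u(t)=U\Pi q$, $R(\lambda,u(t))=UR(\lambda,q)U^*$, $m(\lambda,u(t))=Um(\lambda,q)$, and $\beta(u(t))=\beta(q)$. The function $m=m(\lambda,u(t))$ satisfies
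\begin{equation}\label{meq}
\partial_tm=-i(D^2+2\lambda D)m+2(1+m)\,\partial_x\Pi u .
\end{equation}

(b) The operator $U$ maps $\cD$ onto $\cD$. For $f\in\cD$,
\[
GUf=U(G+2itL_q)f,\qquad\ell(Uf)=\ell(f).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LU}]
By \eqref{P2} and \eqref{BO}, $\cP\Pi u=iD^2\Pi u-\partial_x\Pi(u^2)=\partial_t\Pi u$. Since $\cP$ is skew-symmetric, $\|\Pi u(t)-U_q(t)\Pi q\|$ is constant, hence zero. The other identities in (a) follow from $L_{u(t)}=UL_qU^*$. For \eqref{meq} we substitute $\Pi(um)=(D+\lambda)m-\Pi u$ in $\partial_tm=\cP m$.

For part (b), formula \eqref{P} gives, on $H^2_+$,
\begin{equation}\label{tauP}
[\tau_s,\cP]=i(2sD+s^2)\tau_s-2i\tau_sT_u\min(D,s).
\end{equation}
The right-hand side is defined on $H^1_+$. After division by $s\le1$ it is bounded from $H^1_+$ to $L^2_+$, uniformly in $s$ and locally uniformly in time, and it converges strongly to $2iL_u$ as $s\to0$. Differentiating $\ip{\tau_sU_q(t)f}{U_q(t)g}$ for $f,g\in H^2_+$, we find
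\[
U^*\tau_sUf-\tau_sf=\int_0^tU_q(t')^*[\tau_s,\cP(t')]U_q(t')f\,dt' .
\]
By \eqref{tauP} and density this holds for $f\in H^1_+$. Hence $s^{-1}(U^*\tau_sUf-\tau_sf)\to2itL_qf$. So, for $f\in H^1_+$, we have $f\in\Dom G$ if and only if $Uf\in\Dom G$, and the first identity follows.

By \eqref{P}, the Fourier transform of $(\cP-iD^2)g$ is bounded by $\xi\|u\|\|g\|$. Duhamel's formula gives
\[
|\widehat{Uf}(\xi)-e^{it\xi^2}\widehat f(\xi)|\leq C_{u,t}\,\xi\,\|f\|\quad\text{for a.e. }\xi>0,
\]
first for $f\in H^2_+$ and then for $f\in L^2_+$. For $f\in\cD$ we let $\xi\to0$.
\end{proof}

We show next that an operator which almost commutes with $G$, and almost preserves $\ell$, is close to the identity at bounded frequencies.

\begin{lemma}\label{Lrigid}
Let $Z$ be a bounded operator on $L^2_+$ with $Z\cD\subseteq\cD$. Assume that
\begin{equation}\label{almost}
\|[G,Z]g\|\leq\eps(\|g\|+|\ell(g)|),\qquad|\ell(Zg)-\ell(g)|\leq\eps\|g\|\qquad\text{for all }g\in\cD .
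\end{equation}
Then $\|P_{\leq N}(Z-1)\|\leq4N\eps$ for every $N\geq1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lrigid}]
Let $g\in\cD$, $\|g\|=1$, and $d(s)=\tau_sZg-Z\tau_sg\in\cD$. Then $d(0)=0$ and $\partial_sd=Gd+[G,Z]\tau_sg$. Since $\ell(\tau_sg)=\widehat g(s)$, \eqref{green} gives
\[
\frac d{ds}\|d\|^2+|\ell(d)|^2\leq2e(s)\|d\|,\qquad e(s)=\eps(1+|\widehat g(s)|).
\]
We have $\int_0^Ne\leq2N\eps$. Hence $\|d(s)\|\leq2N\eps$ on $[0,N]$, and then $\int_0^N|\ell(d)|^2\,ds\leq8N^2\eps^2$. Finally $\ell(d(s))=\widehat{Zg}(s)-\ell(Z\tau_sg)$ and $|\ell(Z\tau_sg)-\widehat g(s)|\leq\eps$. So $\|\widehat{Zg}-\widehat g\|_{L^2(0,N)}\leq\sqrt8N\eps+\sqrt N\eps$.
\end{proof}

The following is our main linear estimate. It involves the potentials only through $\beta$ and the resolvents.

\begin{proposition}\label{Pmain}
For $j=1,2$ let $q_j\in\cO$, $\beta(q_j)\leq A$, $|t_j|\leq T$, $f_j\in H^1_+$, and $\ip{(L_{q_j}+2)f_j}{f_j}\leq B^2$. Let $\eta=\|R(1,q_1)-R(1,q_2)\|+|t_1-t_2|$. Then, for $N\geq1$,
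\[
\big\|P_{\leq N}\big(U_{q_1}(t_1)f_1-U_{q_2}(t_2)f_2\big)\big\|\leq2\|f_1-f_2\|+C_{A,T}\,BN\eta^{1/5}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Since $\|f_j\|\leq B$, we may assume that $\eta\leq1$. Let $\lambda\geq2$, $L_j=L_{q_j}$, $U_j=U_{q_j}(t_j)$, and $J_j=\lambda R(\lambda,q_j)$. As $L_j>-1$, the spectral theorem gives
\begin{equation}\label{spec}
\|J_j\|\leq2,\quad\|L_jJ_j\|\leq\lambda,\quad\|(1-J_j)f_j\|^2\leq2B^2/\lambda,\quad\|m(\lambda,q_j)\|^2\leq2A/\lambda .
\end{equation}
By Lemma \ref{Lcomm} and \eqref{spec}, each $J_j$ satisfies \eqref{almost} with $\eps=C_A\lambda^{-1/2}$. Hence so does $J_1J_2$.

Let $Z=U_1J_1J_2U_2^*$. For $g\in\cD$ let $f=U_2^*g\in\cD$. Lemma \ref{LU} (b) gives $\ell(g)=\ell(f)$, $\ell(Zg)=\ell(J_1J_2f)$, and
\[
U_1^*[G,Z]g=[G,J_1J_2]f+2i(t_1-t_2)L_1J_1J_2f+2it_2J_1(L_1-L_2)J_2f .
\]
The resolvent identity shows that
\[
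J_1(L_1-L_2)J_2=(L_1+1)J_1\,\big[R(1,q_2)-R(1,q_1)\big]\,(L_2+1)J_2,
\]
and this operator has norm at most $\lambda^2\eta$. Thus $Z$ satisfies \eqref{almost} with $\eps=C_{A,T}(\lambda^{-1/2}+\lambda^2\eta)$. We write
\[
U_1f_1-U_2f_2=U_1\big[(1-J_1)f_1+J_1(f_1-f_2)+J_1(1-J_2)f_2\big]+(Z-1)U_2f_2 .
\]
By \eqref{spec} and Lemma \ref{Lrigid},
\[
\|P_{\leq N}(U_1f_1-U_2f_2)\|\leq2\|f_1-f_2\|+C_{A,T}BN(\lambda^{-1/2}+\lambda^2\eta).
\]
We take $\lambda=2\eta^{-2/5}$, or let $\lambda\to\infty$ if $\eta=0$.
\end{proof}

\section{Proofs of Theorems \ref{Main2} and \ref{Main3}}\label{proof2}

\begin{proof}[Proof of Theorem \ref{Main3}]
By Lemmas \ref{Lgauge} and \ref{LU} (a), the formula
\[
\Phi_t\psi=M^{-1}\big(S^\infty(M(\psi))(t)\big)
\]
defines a flow on $H^\infty_r$ that conserves $E$. This is the only possible definition, which proves uniqueness. By Lemma \ref{LE} (a), $\|\psi\|_{H^{1/2}}\leq A$ implies $\|\Phi_t\psi\|_{H^{1/2}}\leq C_A$ for all $t$.

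We first prove \eqref{holder} for smooth $\psi_j$. We may assume that $d=\|\psi_1-\psi_2\|+|t_1-t_2|\in(0,1]$. Let $q_j=M(\psi_j)$ and $m_j=m(1,q_j)$. Then
\[
\ip{(L_{q_j}+2)m_j}{m_j}=E(\psi_j)+\|m_j\|^2\leq C_A,\qquad U_{q_j}(t)m_j=e^{\Pi\Phi_t\psi_j}-1 .
\]
Lemma \ref{LE} (c) gives $\|m_1-m_2\|\leq C_Ad^{1/2}$. Proposition \ref{Pres} then gives $\|R(1,q_1)-R(1,q_2)\|\leq C_Ad^{1/4}$. We use Proposition \ref{Pmain} for the low frequencies and Lemma \ref{LE} (c) for the high frequencies:
\[
\|U_{q_1}(t_1)m_1-U_{q_2}(t_2)m_2\|\leq C_{A,T}(Nd^{1/20}+N^{-1/4}).
\]
For $N=d^{-1/25}$ the right-hand side is $C_{A,T}d^{1/100}$. One more use of Lemma \ref{LE} (c) yields \eqref{holder}.

Given $\psi\in H^{1/2}_r$, choose $\psi_n\in H^\infty_r$ with $\psi_n\to\psi$ in $H^{1/2}$. We define $\Phi_t\psi$ as the limit of $\Phi_t\psi_n$ in $L^2$. By \eqref{holder} the limit exists and does not depend on the sequence. By Lemma \ref{LE} it belongs to $H^{1/2}_r$, and
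\[
E(\Phi_t\psi)\leq\lim E(\psi_n)=E(\psi).
\]
The bound \eqref{holder} passes to the limit, and it allows us to pass to the limit in $\Phi_s\Phi_t\psi_n=\Phi_{s+t}\psi_n$. Thus $\Phi$ is a flow on $H^{1/2}_r$. In particular $E(\psi)=E(\Phi_{-t}\Phi_t\psi)\leq E(\Phi_t\psi)$, so $E$ is conserved.

Finally, let $(t_n,\psi_n)\to(t,\psi)$ in $\R\times H^{1/2}_r$. Then $\Phi_{t_n}\psi_n\to\Phi_t\psi$ in $L^2$, and $E(\Phi_{t_n}\psi_n)=E(\psi_n)\to E(\Phi_t\psi)$. By Lemma \ref{LE} (b) the convergence holds in $H^{1/2}$.
\end{proof}

Joint continuity and Lemma \ref{LE} (a) imply that
\begin{equation}\label{conv}
\psi_n\to\psi\text{ in }H^{1/2}_r\quad\Longrightarrow\quad M(\Phi_t\psi_n)\to M(\Phi_t\psi)\text{ in }C([-T,T]:Y).
\end{equation}

\textbf{Remark:} Both factors of the last term in \eqref{meq} have nonnegative frequencies. Hence
\begin{equation}\label{force}
\|P_{\leq N}[(1+m)\partial_x\Pi u]\|\leq C_N(1+\|m\|)\|P_{\leq N}u\|\leq C_N(1+\|m\|)\|u\|_Y .
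\end{equation}
So, for every $\psi\in H^{1/2}_r$, the functions $u=M(\Phi_t\psi)$ and $m=e^{\Pi\Phi_t\psi}-1$ satisfy \eqref{meq} with $\lambda=1$ on every bounded range of frequencies. In this gauged sense the limits solve the equation, although $u^2$ need not be defined.

\begin{proof}[Proof of Theorem \ref{Main2}]
The mapping $\phi\mapsto\lambda\phi(\lambda\,\cdot)$ is an isomorphism of $Y$, and it takes $K(a,\kappa,A)$ onto $K(a,\lambda\kappa,A)$. So we may assume that $\kappa=1$. The set $K(a,1,A)$ is closed, convex, and translation-invariant. It is therefore preserved by convolution with Gaussian approximate identities, which proves density.

Let $\phi_n\in H^\infty_r\cap K(a,1,A)$ converge in $Y$. By Proposition \ref{Pinv} and \eqref{conv}, $S^\infty_T(\phi_n)$ converges in $C([-T,T]:Y)$. Since this holds for every such sequence, the continuous extension exists. The claim for $a=1$ is proved at the end of the next section.
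\end{proof}

\section{Proof of Theorem \ref{Main1}}\label{proof1}

For $\lambda\geq1$ let $N_\lambda(f)=\int_0^\infty(\xi+\lambda)^{-1}|\widehat f(\xi)|^2\,d\xi$. If $\alpha\geq1$ and $\widehat f$ is supported in $[0,\infty)$, then
\begin{equation}\label{equiv}
\|f\|_{X^\alpha}^2\approx\int_1^\infty N_\lambda(f)\log^{\alpha-1}(2\lambda)\,\frac{d\lambda}\lambda ,
\end{equation}
as one sees by splitting the integral at $\lambda=2+\xi$. For $q\in X^1_r$ let $b_\lambda(q)$ be the Hilbert--Schmidt norm of $(D+\lambda)^{-1/2}T_q(D+\lambda)^{-1/2}$, as in \cite{Tal}. Then
\begin{equation}\label{HS}
b_\lambda(q)^2=\frac1{2\pi}\int_0^\infty\!\!\int_0^\infty\frac{|\widehat q(\xi-\eta)|^2}{(\xi+\lambda)(\eta+\lambda)}\,d\xi d\eta=\frac1\pi\int_\lambda^\infty N_\mu(\Pi q)\,\frac{d\mu}\mu .
\end{equation}
Thus $b_1$ is an equivalent norm on $X^1_r$, and $b_1(\lambda^{-1}q(\cdot/\lambda))=b_\lambda(q)$ decreases to $0$ as $\lambda\to\infty$. Moreover
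\begin{equation}\label{form}
\pm T_q\leq b_\lambda(q)(D+\lambda).
\end{equation}

\textbf{Remark:} Let $\phi_1\in X^1_r$ and $0\leq\phi_2\in L^1$. Choose $\kappa\geq1$ with $b_\kappa(\phi_1)\leq1/4$. By \eqref{form} and the Cauchy--Schwarz inequality, $\phi_1-\phi_2$ satisfies \eqref{K} with $a=1/2$ and $A=4N_\kappa(\Pi\phi_1)+\|\phi_2\|_{L^1}$. In the same way, a convergent sequence in $X^1_r$ lies in a single set $K(1/2,\kappa,A)$. These sets increase with their parameters, so the extensions in Theorems \ref{Main1} and \ref{Main2} are all consistent.

\begin{proof}[Proof of Theorem \ref{Main1} (a)]
Let $q\in H^\infty_r$ satisfy $b_1(q)\leq1/4$, and let $u=S^\infty(q)$. By \eqref{form}, $q\in\cO$. At any time with $b_1(u(t))\leq1/2$, \eqref{form} gives
\[
\tfrac23N_\lambda(f)\leq\ip{R(\lambda,u(t))f}f\leq2N_\lambda(f),\qquad\lambda\geq1,\ f\in L^2_+ .
\]
By Lemma \ref{LU} (a), at such a time,
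\begin{equation}\label{three}
N_\lambda(U_q(t)f)\leq3N_\lambda(f),\qquad\lambda\geq1,\ f\in L^2_+ .
\end{equation}
Taking $f=\Pi q$ and using \eqref{HS}, we get $b_1(u(t))\leq\sqrt3/4<1/2$. By continuity in $t$, \eqref{three} holds for all $t\in\R$. In view of \eqref{equiv},
\begin{equation}\label{Ubound}
\|U_q(t)f\|_{X^\alpha}\leq C_\alpha\|f\|_{X^\alpha},\qquad t\in\R,\ f\in L^2_+ .
\end{equation}

Now let $\phi_n\in H^\infty_r$ converge to $\phi$ in $X^\alpha$. It suffices to show that $u_n=S^\infty(\phi_n)$ is a Cauchy sequence in $C([-T,T]:X^\alpha)$ for every $T$. After rescaling and discarding finitely many terms, we may assume that $b_1(\phi)\leq1/8$ and $b_1(\phi_n)\leq1/4$. Then $\beta(\phi_n)\leq2N_1(\Pi\phi_n)\leq C$. Also $(D+1)^{1/2}R(1,\phi_n)(D+1)^{1/2}$ has norm at most $2$, so
\[
\|R(1,\phi_n)-R(1,\phi_k)\|\leq4b_1(\phi_n-\phi_k)\to0\quad\text{as }n,k\to\infty .
\]

Fix $f\in H^1_+$. By \eqref{form}, $\ip{(L_{\phi_n}+2)f}f$ is bounded. Proposition \ref{Pmain} shows that, for each $N$,
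\[
\sup_{|t|\leq T}\|P_{\leq N}(U_{\phi_n}(t)-U_{\phi_k}(t))f\|\to0 .
\]
The norm of $P_{>N}:L^2\to X^\alpha$ tends to $0$ as $N\to\infty$. So $U_{\phi_n}(t)f$ is a Cauchy sequence in $C([-T,T]:X^\alpha)$. Since $\Pi u_n(t)=U_{\phi_n}(t)\Pi\phi_n$, \eqref{Ubound} gives
\[
\limsup_{n,k\to\infty}\ \sup_{|t|\leq T}\|\Pi u_n(t)-\Pi u_k(t)\|_{X^\alpha}\leq2C_\alpha\|\Pi\phi-f\|_{X^\alpha}.
\]
The right-hand side is arbitrarily small for suitable $f$, and $u_n=2\re\Pi u_n$. This proves that the continuous extension exists. It is unique by density. The bound in the theorem follows from \eqref{Ubound} on the open set $\{b_1<1/4\}$, and in general by undoing the rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1} (b)]
We construct a nonzero $\psi\in H^{1/2}_r$ with $M(\psi)=0$, and show that $M(\Phi_t\psi)$ does not remain zero.

\textbf{Step 1: the gauge.} For $z\in\C_+$ let
\[
W(z)=1+\int_0^\infty\frac{e^{iz\xi}}{1+\xi}\,d\xi=1+\int_0^\infty\frac{e^{-r}}{r-iz}\,dr .
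\]
We have $|r-iz|\approx r+|z|$ and $\re\,(r-iz)^{-1}\geq r(r+|z|)^{-2}$. It follows that
\begin{equation}\label{W}
\re W\geq1,\qquad|W(z)|\approx\log(2+1/|z|),\qquad|W'(z)|\leq C\min(|z|^{-1},|z|^{-2}).
\end{equation}
Let $h=\log W$, with the principal branch. Then $|h|\leq|W-1|$, so $h\in L^2_+$. By \eqref{W},
\[
\|D^{1/2}h\|^2=2\iint_{\C_+}|W'/W|^2\,dxdy<\infty .
\]
Hence $\psi=2\re h\in H^{1/2}_r$. For $\eps\in(0,1)$ the functions $\psi_\eps=2\re h(\cdot+i\eps)$ belong to $H^\infty_r$, and $\psi_\eps\to\psi$ in $H^{1/2}$ as $\eps\to0$. Let $q_\eps=M(\psi_\eps)$ and $u_\eps=S^\infty(q_\eps)$. By \eqref{conv}, $u_\eps$ converges in $C([-T,T]:Y)$ to $u(t)=M(\Phi_t\psi)$.

\textbf{Step 2: the data.} Let $W_\eps=W(\cdot+i\eps)$. By Lemma \ref{Lgauge}, $m(1,q_\eps)=W_\eps-1$. Thus
\[
\Pi(q_\eps W_\eps)=(D+1)(W_\eps-1)=\frac i{x+i\eps}.
\]
The function $\overline{W_\eps}$ extends to a bounded holomorphic function in the lower half-plane, with value $W(2i\eps)>0$ at $-i\eps$. Therefore
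\[
\Pi(q_\eps|W_\eps|^2)=\Pi\Big(\overline{W_\eps}\,\frac i{x+i\eps}\Big)=\frac{iW(2i\eps)}{x+i\eps}.
\]
Taking twice the real part, we find
\[
q_\eps(x)=\frac{2\eps\,W(2i\eps)}{(x^2+\eps^2)\,|W(x+i\eps)|^2}.
\]
Let $\Lambda=\log(2+1/\eps)$. For $y\in\R$, \eqref{W} gives
\[
\Lambda\leq\log|y+i|+\log\Big(2+\frac1{\eps|y+i|}\Big)\leq C\log(2+|y|)\,|W(\eps y+i\eps)| .
\]
Hence
\[
0\leq q_\eps(\eps y)\leq\frac C{\eps\Lambda}\cdot\frac{\log^2(2+|y|)}{1+y^2},
\]
and so
\begin{equation}\label{small}
\|q_\eps\|_{L^1}+\eps^{1/2}\|q_\eps\|+\eps^{-1/2}\|xq_\eps\|\leq C/\Lambda .
\end{equation}
We use the $L^1$ bound for $|\xi|\leq1/\eps$ and the $L^2$ bound for $|\xi|\geq1/\eps$. This gives $\|q_\eps\|_{X^\alpha}^2\leq C\Lambda^{\alpha-1}$ for $\alpha\in[0,1]$. Thus $q_\eps$ is bounded in $X^1$, and tends to $0$ in $L^1$ and in every $X^\alpha$ with $\alpha<1$. In particular $u(0)=0$.

\textbf{Step 3: the limit is not zero.} Let $f_\eps(t)=m(1,u_\eps(t))$ and $g_\eps(t)=m(2,u_\eps(t))$. By Lemma \ref{LU} (a), their $L^2$ norms and their inner product do not depend on $t$. We have $f_\eps(0)\to f$ in $L^2$, where $\widehat f(\xi)=\sqrt{2\pi}/(1+\xi)$ for $\xi\geq0$. Since $g_\eps(0)=(L_{q_\eps}+1)(L_{q_\eps}+2)^{-1}f_\eps(0)$, the lower bound in \eqref{dict} gives
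\[
\|g_\eps(0)\|\leq C,\qquad\ip{f_\eps(0)}{g_\eps(0)}\geq C^{-1}.
\]
Along a sequence $\eps\to0$ we therefore have $g_\eps(0)\to g\neq0$ weakly in $L^2$.

On $(0,\infty)$, the function $(\xi+2)\widehat{g_\eps(0)}$ is the Fourier transform of $q_\eps(1+g_\eps(0))$. By \eqref{small}, $xq_\eps(1+g_\eps(0))\to0$ in $L^2+L^1$. So $(\xi+2)\widehat g$ has derivative zero on $(0,\infty)$. That is, $\widehat g(\xi)=\gamma/(2+\xi)$ for a constant $\gamma\neq0$.

Suppose that $u\equiv0$ on $[0,T]$. By \eqref{meq} and \eqref{force}, for each $N$,
\[
P_{\leq N}\big[f_\eps(T)-e^{-iT(D^2+2D)}f_\eps(0)\big]\to0,\qquad P_{\leq N}\big[g_\eps(T)-e^{-iT(D^2+4D)}g_\eps(0)\big]\to0
\]
in $L^2$. Lemma \ref{LE} (c) gives $\|P_{>N}f_\eps(t)\|\leq CN^{-1/4}$, uniformly in $\eps$ and $t$. We may thus pass to the limit in $\ip{f_\eps(0)}{g_\eps(0)}=\ip{f_\eps(T)}{g_\eps(T)}$. The result is $\ip fg=\ip{e^{2iTD}f}g$, or
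\[
\int_0^\infty\frac{1-e^{2iT\xi}}{(1+\xi)(2+\xi)}\,d\xi=0 .
\]
This is impossible, because the integral has positive real part. So $u$ does not vanish identically on any interval $[0,T]$. Part (b) follows with $\phi_n=q_{2^{-n}}$.
\end{proof}

It remains to treat the case $a=1$ of Theorem \ref{Main2}. By \eqref{Q} and \eqref{dict}, $Q_{q_\eps}\leq E(\psi_\eps)$ on $H^1_+$. So $0$ and all the $q_\eps$ belong to $K(1,1,A)$ once $A\geq\sup_\eps E(\psi_\eps)$. Since $q_\eps\to0$ in $Y$ while $S_T^\infty(q_\eps)\not\to0$, the mapping $S^\infty_T$ is not continuous on $H^\infty_r\cap K(1,1,A)$. This completes the proof of Theorem \ref{Main2}.

\end{document}
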